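\documentclass[journal]{IEEEtran}
\usepackage{amsmath,amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{corollary}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{assumption}[thm]{Assumption}
\newcommand{\R}{\mathbb{R}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\bE}{\mathbb{E}}
\newcommand{\bB}{\mathbb{B}}
\newcommand{\eps}{\varepsilon}
\newcommand{\longthmtitle}[1]{\mbox{}{\bf\textit{(#1).}}}

\begin{document}

\title{A characterization of the convex costs for random matching in the plane}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Two independent uniform samples of size $N$ in the unit square can be matched with typical displacement of order $\sqrt{\log N/N}$. This paper determines which even convex costs remain bounded on average at that scale. In dimension three and higher, Talagrand answered the corresponding question in 1994 in terms of the volumes of the level sets of the cost. We show that areas do not suffice in the plane. Our necessary and sufficient condition also counts the levels over which these sets stop growing in some direction, and it gives the best scaling factor up to universal constants. For sufficiency, we transport mass along a flow that is built scale by scale and steered by a Lyapunov function. For necessity, we study worst-case expectations of the displacement. As an application we obtain the sharp form of Shor's matching theorem: when one coordinate of the displacement is bounded, the threshold for the other is $\exp(x^2/\log\log x)$. We also find the exact order of the constant in Talagrand's ultimate matching problem, for all exponents and sample sizes.
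\end{abstract}

\section{Introduction}

Matching theorems quantify how far the points of a random sample must move to become evenly distributed. They underlie error bounds for empirical measures and the average-case analysis of packing algorithms. Different uses call for different costs: the mean displacement, the largest one, or a hard bound in one direction combined with a soft bound in another. The plane is the critical case, because all length scales contribute equally to the displacement, and its matching theorems have been proved one cost at a time. Here we seek a single criterion that decides, for any convex cost, whether a good matching exists.

\textit{Literature review:} Put $\sigma=\sqrt{\log N/N}$. The optimal mean displacement has order $\sigma$ \cite{AKT}, and the optimal largest displacement has order $\sigma(\log N)^{1/4}$ \cite{LS}. The first bound was upgraded to a square-exponential moment in \cite{TY}. Shor \cite{Shor} proved that one coordinate can be kept uniformly of order $\sigma$ while the other is of order $\sigma$ on average, and \cite{T94a} improved this average to a stretched-exponential moment. In dimension at least three, Talagrand \cite{T94b} described all the affordable convex costs, under mild regularity conditions. For the plane, his ultimate matching conjecture \cite{Tbook} proposes an answer within a one-parameter family of exponential costs. To our knowledge, no description covering general costs has been given in the plane.

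The closest recent work is \cite{AGGT}, which finds the limiting constant for every power cost on the torus. It interprets scale as time, and reduces the problem to martingale control and a parabolic Monge--Amp\`ere equation. The works \cite{OP,COP,COPW} study the largest displacement and its dual isoperimetric problem. These papers give finer information than we do, but for specific isotropic costs.

Our construction resembles a scheme of Boskos, Cort\'es, and Mart{\'\i}nez \cite{BCM} for dynamic ambiguity sets. They push samples forward through a flow, which keeps them i.i.d., and bound the growth of trajectories by a Lyapunov function. They stop at an effective horizon and add the remaining error by the triangle inequality. In their setting the vector field is given. We let time run over spatial scales and choose the field by feedback. Recursive cutting goes back to \cite{AKT}, the passage from a flux to a coupling is used in \cite{AST}, and our Lyapunov function is a logarithmic barrier modeled on supersolutions of the equation in \cite{AGGT}.

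\textit{Statement of contributions:} Our first contribution is a necessary and sufficient condition on a convex cost for the existence of matchings at scale $\sigma$. The level sets of the cost may be eccentric and may rotate from one level to the next. Our second contribution is a two-sided estimate of the best scaling factor at finite $N$. Our third contribution is to evaluate the criterion on coordinatewise costs. This gives the exact threshold in Shor's theorem and the exact growth of the constant in Talagrand's family\footnote{We write $\|\cdot\|$ for the Euclidean and operator norms, $\bB$ for the closed unit disc, $u\wedge v$ for the determinant of two vectors, $|D|$ for area, $\#I$ for cardinality, and $[1:n]=\{1,\dots,n\}$. A matrix is unimodular if its determinant is $\pm1$. For a symmetric convex body $D$, its support function is $h_D(\theta)=\max_{v\in D}\theta\cdot v$, and $\|\cdot\|_D$ is the norm with unit ball $D$. The letters $c,C$ denote positive universal constants that may change from line to line; $a\lesssim b$ means $a\le Cb$, and $a\asymp b$ means $a\lesssim b\lesssim a$. Throughout, $K=\log N$, $\sigma=\sqrt{K/N}$, and $N$ exceeds a universal constant.}.

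\section{Problem Formulation}\label{sec:pf}

Let $X_1,\dots,X_N,Y_1,\dots,Y_N$ be independent and uniform on $[0,1]^2$. A matching is a permutation $\pi$ of $[1:N]$, and its normalized displacements are $(X_i-Y_{\pi(i)})/\sigma$.

\subsection{Motivating example}

Suppose that the first coordinate of the normalized displacement must stay bounded, and the second is charged a cost $\psi$. The following informal argument suggests how fast $\psi$ may grow. The results of \cite{AKT,LS} indicate that a set containing all but a fraction $e^{-s}$ of the displacements must have area at least of order $\sqrt s$. If area were the only obstruction, we could take $\psi(x)=\exp(x^2)$. However, the levels $s=2,4,8,\dots$ must then all share one horizontal interval. We will see that this sharing has a price, which grows with the number of levels.

\subsection{Admissible costs}

\begin{assumption}\longthmtitle{Class of costs}\label{as:cost}
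The function $\Psi:\R^2\to[0,\infty]$ is convex, even, and lower semicontinuous. It satisfies $\Psi(0)=0$, $\Psi(v)\to\infty$ as $\|v\|\to\infty$, and $\Psi\le1$ on $\bB$.
\end{assumption}

The last requirement is a normalization for costs that are finite near the origin. We call $L\ge1$ \textit{feasible} if some matching satisfies
\begin{align}\label{eq:feasible}
\frac1N\sum_{i=1}^N\Psi\Big(\frac{X_i-Y_{\pi(i)}}{L\sigma}\Big)\le1 .
\end{align}
Let $L_N(\Psi)$ be the infimum of the feasible $L$. The cost is \textit{admissible} if $\bP(L_N(\Psi)\le L)\to1$ for some finite $L$.

\textit{Problem statement:} Under Assumption~\ref{as:cost}, characterize the admissible costs and estimate $L_N(\Psi)$ in terms of the level sets of $\Psi$.

Section~\ref{sec:main} states the solution. Sections~\ref{sec:upper} and~\ref{sec:lower} prove its two halves, and Section~\ref{sec:app} applies it.

\section{Characterization of Admissible Costs}\label{sec:main}

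Consider the nested symmetric convex bodies
\[
E_j:=\{v\in\R^2\,|\,\Psi(v)\le\exp(2^j)\},\qquad j\ge1 .
\]
A nonempty set $I$ of indices is a \textit{plateau} if, for some unit vector $\theta$,
\[
\sup_{j\in I}h_{E_j}(\theta)\le2\inf_{j\in I}h_{E_j}(\theta).
\]
Singletons are plateaus, and so are nonempty subsets of plateaus. Let $\Lambda_n(\Psi)$ be the larger of $1$ and
\begin{align}\label{eq:Lambda}
\max_{\text{plateaus }I\subset[1:n]}\big(\log(1+\#I)\big)^{1/4}\,\min_{j\in I}\Big(\frac{2^{j/2}}{|E_j|}\Big)^{1/2}.
\end{align}

\begin{thm}\longthmtitle{Best scaling factor}\label{thm:main}
Let $J=\lfloor\log_2K\rfloor+1$ and $J'=\lfloor(\log_2K)/10\rfloor$. There are universal constants $c,C>0$ such that, uniformly over all $\Psi$ satisfying Assumption~\ref{as:cost},
\[
\bP\big(c\,\Lambda_{J'}(\Psi)\le L_N(\Psi)\le C\,\Lambda_J(\Psi)\big)\to1
\]
as $N\to\infty$.
\end{thm}

\begin{corollary}\longthmtitle{Summation test}\label{cor:test}
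A cost $\Psi$ is admissible if and only if there is $a>0$ such that
\begin{align}\label{eq:test}
\sum_{j\in I}\exp\big(-a\,2^{-j}|E_j|^2\big)\le\frac12\quad\text{for every plateau }I.
\end{align}
Otherwise, $L_N(\Psi)\to\infty$ in probability.
\end{corollary}
\begin{IEEEproof}
By Theorem~\ref{thm:main}, it suffices to show that \eqref{eq:test} holds for some $a$ exactly when $\Lambda:=\sup_n\Lambda_n<\infty$. Put $\lambda_j=2^{-j/2}|E_j|$, and list the values on a finite plateau as $\lambda_{(1)}\le\lambda_{(2)}\le\cdots$. The indices of the first $r$ values form a plateau, so
\begin{align}\label{eq:rank}
\Lambda^4\lambda_{(r)}^2\ge\log(1+r).
\end{align}
This gives \eqref{eq:test} with $a=3\Lambda^4$. Conversely, \eqref{eq:test} gives $\log(2\#I)\le a\max_{j\in I}\lambda_j^2$, and so $\Lambda^4\le\max\{1,a\}$.
\end{IEEEproof}

Singletons in \eqref{eq:test} express the area condition $\inf_j2^{-j/2}|E_j|>0$. Longer plateaus express the additional obstruction.

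\section{Matchings from a Steered Flow}\label{sec:upper}

In this section we prove the upper bound in Theorem~\ref{thm:main}, by coupling each sample with Lebesgue measure. We write $\Lambda=\Lambda_J(\Psi)$.

\subsection{Recursive cutting}

The \textit{density} of a region $Q$ is $\rho(Q)=\#\{i\,|\,X_i\in Q\}/(N|Q|)$. We first divide $[0,1]^2$ into $m^2$ equal grid squares, with $m=\lceil K^{1/4}\rceil$. By Bernstein's inequality, all their densities are within $\sigma$ of $1$ with probability tending to one. We condition on such counts for the rest of the section. We also ignore the null set of points that lie on cutting lines.

A \textit{frame} is a parallelogram $P=x_P+A[-\frac12,\frac12]^2$, and its \textit{shape} is the unimodular matrix $S=A/\sqrt{|\det A|}$. The grid squares are the frames of generation $0$. A \textit{round} subdivides $P$ into frames of the next generation, whose shapes approximate a unimodular \textit{target} $B$.

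To describe a round, use coordinates in which $P$ is the unit square. Let $\chi=\|S^{-1}B\|\ge1$. After possibly exchanging the coordinates, the ellipse $S^{-1}B\bB$ has its major axis along $(1,\beta)$ with $|\beta|\le1$. Consider the trapezoids
\[
\mathcal T_\delta=\{x\,|\,|x_1|\le\delta/2,\ 0\le x_2\le\delta+\beta x_1\}.
\]
The \textit{plan} of the round consists of the following cuts.
\begin{enumerate}
\item[(a)] Split the square into two equal columns, and split each column by the line of slope $\beta$ through its center. This single cut gives four copies of $\mathcal T_{1/2}$, up to translation and point reflection.
\item[(b)] Cut each copy of $\mathcal T_\delta$ into the two copies of $\mathcal T_{\delta/2}$ that stand on the halves of its base and the two parallelograms above them. The latter have sides $\frac\delta2(1,\beta)$ and $(0,\delta(\frac12\pm\frac\beta4))$.
\item[(c)] Halve each such parallelogram $r$ times in succession by lines of slope $\beta$, where $2^r\le\chi^2<2^{r+1}$. The resulting parallelograms are the \textit{children} of $P$.
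\end{enumerate}
Every piece of a cut has between $1/8$ and $1/2$ of the area of the region being cut.

We attempt the cuts from the top down. A cut is \textit{accepted} if all its pieces have density in $[\frac12,\frac32]$. Otherwise, the region becomes a \textit{terminal cell} and is not subdivided. Every region reached contains a sample, so its area is at least $2/(3N)$. In particular, the procedure stops.

The target of a frame will depend only on the counts revealed along its ancestry. Given the revealed counts, the samples in a region are therefore i.i.d.\ and uniform. As in \cite[Lemma III.1 and Proposition III.2]{BCM}, they remain i.i.d.\ when pushed forward to a reference region, where one estimate serves all scales.

For a cut of $Q$ into pieces $Q_a$, put
\[
Z_Q=\sqrt{N|Q|}\,\max_a|\rho(Q_a)-\rho(Q)|.
\]
The next two results are proved in the Appendix.

\begin{lemma}\longthmtitle{Flux of one round}\label{lem:round}
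For each cut there is a bounded field $u_Q$, vanishing outside $Q$, such that $\operatorname{div}u_Q=\sum_a(\rho(Q_a)-\rho(Q))1_{Q_a}$ in the sense of distributions on $\R^2$. These fields can be chosen so that the following holds. Fix $x\in P$ and condition on the counts revealed before the round. Let $\Delta(x)$ and $\widetilde\Delta(x)$ be the sums of $u_Q(x)$ over the accepted and the attempted cuts of the round, respectively. There is a random variable $Z$ such that:

(i) $\bE\widetilde\Delta(x)=0$ and $\bE e^{cZ^2}\le2$. Both $\Delta(x)$ and $\widetilde\Delta(x)$ belong to $ZN^{-1/2}S\bB$. Also, $Z\lesssim\max Z_Q$, over the attempted cuts with $x\in Q$.

(ii) Suppose that the child $P'\ni x$ is reached, in which case we call the round \textit{complete} for $x$. Then $Z$ depends only on $P'$ and the counts along its ancestry. If $x'\in P'$ and $x-x'\in\vartheta(P'-P')$ with $\vartheta\le1$, then $\Delta(x)-\Delta(x')\in\vartheta ZN^{-1/2}S\bB$.

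(iii) Each child $P'$, with shape $S'$, satisfies $\|B^{-1}S'\|\le3$, $|P'|\le|P|/4$, and $P'-P'\subset\frac34(P-P)$. Each region $R$ of the plan satisfies $R-R\subset C\sqrt{|R|}(S\bB+B\bB)$.
\end{lemma}

For fixed $x$, let $P_0\supset P_1\supset\cdots$ be the frames that contain it, and let $\Delta_k,\widetilde\Delta_k,Z_k$ refer to the round of $P_k$. There are fewer than $K-1$ such rounds. Let $R$ be the terminal cell of $x$. Define $Z_*$ as the maximum of $\sqrt{N|R|}$ and of all $Z_Q$ over attempted cuts with $x\in Q$. It is constant on $R$, and $Z_k\lesssim Z_*$ for all $k$.

\begin{lemma}\longthmtitle{Effective horizon}\label{lem:horizon}
For every $x$ and $u>0$, we have $\bP(Z_*^2>u)\lesssim Ke^{-cu}$.
\end{lemma}

\subsection{Allocation of the level sets to stages}

The flux will be accumulated in stages, where stage $i$ is abandoned with probability at most about $e^{-20s_i}$. In direction $f_i$, the stage contributes a bounded amount. In direction $e_i$, it contributes in proportion to its duration, plus a small fixed charge governed by a number $g_i$. The next result, proved in the Appendix, selects these parameters.

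\begin{lemma}\longthmtitle{Stage parameters}\label{lem:param}
There are indices $j_1<\dots<j_n=J$, vectors $e_i,f_i\in D_i:=E_{j_i}$, and numbers $g_i\in[K^{-1/2},\frac13]$ with the following properties, where $s_i=2^{j_i}$, $s_0=1$, and $M_i=\log(1/g_i)$:

(i) $\Psi\le\exp(2s_{i-1})$ on $D_i/4$;

(ii) $|e_i\wedge f_i|\ge\sqrt{s_iM_i}/(8\Lambda^2)$;

(iii) $\sum_{i\le k}\big(\sqrt{g_i}\,\|e_i\|_{D_k}+\|f_i\|_{D_k}^{1/2}\big)\lesssim1$ for every $k$;

(iv) $g_iK\ge s_k\|f_i\|_{D_k}/6$ for $k\ge i$, and $g_iK\ge s_i/6$.
\end{lemma}

For $i>n$ we reuse the parameters of stage $n$.

\subsection{Lyapunov feedback}

Let $\eps>0$ be a small universal constant. It is fixed in the proof of Proposition~\ref{prop:stage}, and until then implicit constants do not depend on it. The coordinates of stage $i$ are $y=T_i^{-1}v$, where $T_i=(\Lambda\sigma/\eps)[e_i\ f_i]$. We drop the index $i$ when it is fixed.

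Let $\phi(u)=-\log u$ for $u\ge g$, and $\phi(u)=M+1-u/g$ for $u\le g$. For $z=(t,y)\in[0,1]\times\R^2$, define
\begin{align*}
\Phi(z)&=y_2^2+\frac{\phi(t-y_1)+\phi(t+y_1)}{M},\\
\gamma(z)&=\max\{g,\,t-|y_1|\},\qquad
|\delta|_z^2=\frac{\delta_1^2}{M\gamma(z)^2}+\delta_2^2 .
\end{align*}
Below, $\nabla$ acts on $y$. Since $\phi'(u)=-1/\max\{u,g\}$, we have $\Phi(0,0)\le4$ and, almost everywhere,
\begin{align}\label{eq:Phi}
\partial_t\Phi\le-\frac1{M\gamma},\quad|\partial_{y_1}\Phi|\le\frac1{M\gamma},\quad
0\le\delta^\top\nabla^2\Phi\,\delta\le2|\delta|_z^2 .
\end{align}
The inequality $\phi(u)\ge1-u$ and the formula for $\phi$ on negative arguments give
\begin{align}\label{eq:coercive}
\Phi(t,y)\ge y_2^2+\frac{(|y_1|-t)_+}{2Mg}.
\end{align}
In particular, $|\nabla\Phi(z)\cdot\delta|\le7|\delta|_z$ when $\Phi(z)\le10$. For such $z$, let $\mathcal Q$ be the matrix of the quadratic form
\[
\delta\mapsto M\gamma(z)K\big(|\delta|_z^2+s(\nabla\Phi(z)\cdot\delta)^2\big).
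\]
Then $\det\mathcal Q\le MK^2(1+49s)$. Let $B_i(z)$ be the unimodular positive multiple of $T_i\mathcal Q^{-1/2}$. By Lemma~\ref{lem:param}(ii), $\sqrt{\det\mathcal Q}/|\det T_i|\lesssim\eps^2N$. Hence, for any $Z\ge0$, every $\delta\in3ZN^{-1/2}T_i^{-1}B_i(z)\bB$ satisfies
\begin{subequations}\label{eq:step}
\begin{gather}
|\delta|_z^2+s(\nabla\Phi(z)\cdot\delta)^2\lesssim\frac{\eps^2Z^2}{M\gamma(z)K},\label{eq:stepa}\\
|\delta_1|\lesssim\eps Z\sqrt{\gamma(z)/K},\qquad|\delta_2|\lesssim\eps Z/\sqrt{\gamma(z)K}.\label{eq:stepb}
\end{gather}
\end{subequations}
Thus a frame of this shape produces increments nearly tangent to a level curve of $\Phi$.

We now specify the feedback. Before the round of a frame, we choose one \textit{label} $(i,z)$ for all its children and use the target $B_i(z)$. The children of the grid squares receive the label $(1,(0,0))$. Suppose that $P_k$ has a label of stage $i$, and that $p$ is the first generation in its ancestry with that stage. Put
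\[
t_k=\frac{k-p}{K},\qquad W_k=T_i^{-1}\sum_{l=p}^{k-1}\Delta_l(x_{P_k}).
\]
The children of $P_k$ receive the label $(i,(t_{k+1},W_k))$ if
\begin{align}\label{eq:rule}
\Phi(t_{k+1},W_k)\le10\quad\text{and}\quad\big(k=p\ \text{ or }\ Z_{k-1}^2\le gK/\eps\big).
\end{align}
Otherwise, stage $i$ is \textit{abandoned} at $P_k$, and the children receive the label $(i+1,(0,0))$.

\begin{prop}\longthmtitle{Growth within a stage}\label{prop:stage}
For a sufficiently small universal $\eps$, the following holds for all $x$ and $i$.

(i) Stage $i$ is abandoned along the ancestry of $x$ with probability at most $2e^{-20s_i}$.

(ii) Let $P_p,\dots,P_q$ be the frames of stage $i$ that contain $x$, and put $\tau_i=(q-p+1)/K$. Then $y=T_i^{-1}\sum_{k=p}^q\Delta_k(x)$ satisfies
\[
|y_1|\lesssim\tau_i+\sqrt{g_i}+\frac1K\sum_{k=p}^qZ_k^2,\qquad|y_2|\lesssim1+\frac{Z_*}{\sqrt{g_iK}}.
\]
\end{prop}
\begin{IEEEproof}
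Write $z_k=(t_k,w_k)$ for the label of $P_k$, so that $w_p=0$ and $w_k=W_{k-1}$ for $k>p$. Put $\gamma_k=\gamma(z_k)$, $d_k=T_i^{-1}\Delta_k(x)$, and $U_k=\sum_{l=p}^{k-1}d_l$. By Lemma~\ref{lem:round}, $d_k$ satisfies \eqref{eq:step} with $z=z_k$ and $Z=Z_k$. For $l<k$ we have $x_{P_k}-x\in(3/4)^{k-1-l}(P_{l+1}-P_{l+1})$. Therefore
\begin{align}\label{eq:lag}
W_k-U_k=\sum_{l=p}^{k-1}(3/4)^{k-1-l}\delta^{k,l},
\end{align}
where $\delta^{k,l}$ satisfies \eqref{eq:step} with $z=z_l$ and $Z=Z_l$.

Call round $l$ \textit{calm} if $Z_l^2\le gK/\eps$. In a calm round, \eqref{eq:stepb} gives
\begin{align}\label{eq:calm}
|\delta_1|\lesssim\sqrt\eps\,\gamma_l,\qquad|\delta_2|\lesssim\sqrt\eps .
\end{align}

We first prove (ii). If $q>p$, then \eqref{eq:rule} held at $P_p,\dots,P_{q-1}$, so the rounds $p,\dots,q-2$ are calm. Write
\[
y=w_q+(U_{q-1}-W_{q-1})+d_{q-1}+d_q .
\]
By \eqref{eq:coercive} and $Mg\lesssim\sqrt g$, the coordinates of $w_q$ are $O(\tau_i+\sqrt g)$ and $O(1)$. The second term obeys the same bounds, by \eqref{eq:lag}, \eqref{eq:calm}, and $g\le\gamma_l\le g+\tau_i$. For the last two terms, use \eqref{eq:stepb} together with $Z\sqrt{\gamma/K}\le\gamma+Z^2/K$. If $q=p$, only $d_q$ is present. This proves (ii).

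For (i), the probability that some round of the stage is not calm is at most $2Ke^{-cgK/\eps}$. This is at most $e^{-20s}$ for small $\eps$, because $gK\ge\max\{s/6,\sqrt K\}$. It remains to consider abandonment at $P_q$ when the rounds $p,\dots,q-1$ are calm. In that case $\Phi(t_{q+1},W_q)>10$.

The function $\gamma$ is $1$-Lipschitz in $t$ and in $y_1$, and $1/K\le\sqrt\eps\,g$ for large $N$. Suppose that the ratios $\gamma_{l+1}/\gamma_l$ lie in $[0.99,1.01]$ for $p\le l<k$. By \eqref{eq:lag} and \eqref{eq:calm}, the first coordinates of $w_k$, $W_k$, $U_k$, and (if $k<q$) $U_{k+1}$ then differ by $O(\sqrt\eps\,\gamma_k)$. For small $\eps$, it follows that $\gamma/\gamma_k\in[0.99,1.01]$ on the product of $[t_k,t_{k+1}]$ with the convex hull of these points. This set contains $z_{k+1}$ when $k<q$, so by induction these statements hold for all $k\le q$.

Put
\[
a_k=\frac{\eps Z_k}{\sqrt{M\gamma_kK}}\le\sqrt\eps,\qquad\bar a_k=\sum_{l=p}^k(4/5)^{k-l}a_l .
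\]
The slow variation of $\gamma_k$, \eqref{eq:stepa}, and \eqref{eq:lag} give
\[
|d_k|_{z_k}\lesssim a_k,\qquad|W_k-U_k|_{z_k}+|w_k-U_k|_{z_k}\lesssim\bar a_{k-1}.
\]
Taylor's formula and \eqref{eq:Phi} now yield, for $k<q$,
\[
\Phi(t_{k+1},U_{k+1})-\Phi(t_k,U_k)\le\nabla\Phi(z_k)\cdot d_k+C\bar a_k^2-\frac1{2M\gamma_kK}.
\]
They also yield
\[
\Phi(t_{q+1},W_q)\le\Phi(t_q,W_q)\le\Phi(t_q,U_q)+C\sqrt\eps,
\]
so that $\Phi(t_q,U_q)>9$. We have $\sum\bar a_k^2\le25\sum a_k^2$, and the rounds $k<q$ are complete. Summing, we conclude that $\sum_{k=p}^{q-1}\zeta_k>5$, where
\[
\zeta_k=\nabla\Phi(z_k)\cdot T_i^{-1}\widetilde\Delta_k(x)+\frac{C\eps^2Z_k^2-1/2}{M\gamma_kK}.
\]

Define $\zeta_k$ by this formula in every round of stage $i$, calm or not, and set it to zero in all other rounds. The number $\mu=s/(M\gamma_kK)\le6$ is known before the round. The first term of $s\zeta_k$ has conditional mean zero, and by \eqref{eq:stepa} it is bounded by $C\eps Z_k\sqrt\mu$. Expanding the exponential and using $\bE e^{cZ_k^2}\le2$, we obtain for small $\eps$
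\[
\bE[e^{4s\zeta_k}\,|\,\text{past}]\le(1+C\eps^2\mu)e^{-2\mu}\le1 .
\]
The maximal inequality for nonnegative supermartingales bounds the probability that a partial sum exceeds $5$ by $e^{-20s}$. This proves (i).
\end{IEEEproof}

\subsection{From the flux to a matching}

We use the superposition principle \cite[Theorem 8.2.1]{AGS} in the following form. Suppose that a weakly continuous curve $(\mu_t)_{t\in[0,1]}$ of probability measures on $\R^2$ solves $\partial_t\mu_t+\operatorname{div}(b_t\mu_t)=0$, with $b$ bounded and Borel. Then there is a random absolutely continuous path $\Gamma$ such that $\Gamma_t$ has law $\mu_t$ and $\dot\Gamma_t=b_t(\Gamma_t)$ for almost every $t$.

\begin{IEEEproof}[Proof of the upper bound in Theorem~\ref{thm:main}]
By Lemma~\ref{lem:horizon}, there is a universal $C_0$ such that
\[
\bP\big(Z_*^2>C_0\max\{s_k,\sqrt K\}\big)\le e^{-20s_k}\quad\text{for all }k.
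\]
Let $\ell(x)$ be the least $k\le n$ such that $Z_*^2\le C_0\max\{s_k,\sqrt K\}$ and every label chosen by a frame containing $x$ has stage at most $k$. Put $\ell(x)=n+1$ if there is no such $k$. The function $\ell$ is constant on terminal cells. By Proposition~\ref{prop:stage}(i), $\bP(\ell(x)>k)\le3e^{-20s_k}$.

The area of $\{\ell>k\}$ is a sum of $m^2$ independent terms in $[0,m^{-2}]$, one for each grid square. By Chebyshev's inequality, with probability at least $1-n/m^2$,
\begin{align}\label{eq:area}
|\{\ell>k\}|\le2e^{-10s_k}\quad\text{for all }k\in[1:n].
\end{align}
Since $s_n>K$ and terminal cells have area at least $2/(3N)$, this forces $\ell\le n$ everywhere. In particular, $Z_*^2\lesssim K$.

The sum of $Z_k^2$ over the complete rounds is also constant on terminal cells. By Lemma~\ref{lem:round}(i), it exceeds $CK$ at a given point with probability at most $N^{-3}$. The area bound for terminal cells shows that, with probability $1-O(N^{-2})$, this happens nowhere. Adding the last round, we may assume that $\sum_kZ_k^2\lesssim K$ everywhere.

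Let $\rho_0$ be the piecewise constant density of the grid, and put $\bar\rho(x_2)=\int_0^1(\rho_0-1)dx_1$. Define
\[
V_0=\Big(\int_0^{x_1}(\rho_0-1-\bar\rho)\,dx_1',\ \int_0^{x_2}\bar\rho\,dx_2'\Big)
\]
on the unit square, and $V_0=0$ outside. Then $\|V_0\|\le3\sigma$. The field $V=V_0+\sum u_Q$, summed over accepted cuts, satisfies $\operatorname{div}V=(\rho-1)1_{[0,1]^2}$. Here $\rho\in[\frac12,\frac32]$ equals $\rho(R)$ on each terminal cell $R$.

Fix $x$ and put $k=\ell(x)$. The field $V_0$ and round $0$ contribute $O(\sigma)$ to $V(x)$, and $\bB\subset D_k$. Moreover,
\[
\frac{Z_*}{\sqrt{g_iK}}\|f_i\|_{D_k}\lesssim\Big(1+\sqrt{\frac{s_k}{g_iK}}\Big)\|f_i\|_{D_k}\lesssim\|f_i\|_{D_k}^{1/2}
\]
for $i\le k$, by Lemma~\ref{lem:param}(iv). We now sum Proposition~\ref{prop:stage}(ii) over $i\le k$. Using $\sum\tau_i\le1$, $\sum Z_l^2\lesssim K$, and Lemma~\ref{lem:param}(iii), we get $\|V(x)\|_{D_k}\lesssim\Lambda\sigma$. The same bound holds for every vector of $R-R$, where $R$ is the terminal cell of $x$. This follows from Lemma~\ref{lem:round}(iii) and \eqref{eq:stepb}, since $\sqrt{|R|}\le Z_*N^{-1/2}$. Hence there is $\widehat L\lesssim\Lambda\sigma$ such that
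\[
2V(x)\in\tfrac18\widehat LD_{\ell(x)},\qquad R-R\subset\tfrac18\widehat LD_{\ell(x)}.
\]

Apply the superposition principle to the densities $\rho_t=1+t(\rho-1)$ on the square, with $b_t=-V/\rho_t$. Let $X$ be chosen uniformly among the samples in the terminal cell of $\Gamma_1$. Then $\Gamma_0$ is uniform on the square, and $X$ is uniform on the sample. Write $X-\Gamma_0=\int_0^1b_t(\Gamma_t)dt+(X-\Gamma_1)$. Jensen's inequality, Lemma~\ref{lem:param}(i), and \eqref{eq:area} give
\begin{align*}
\bE\,\Psi\Big(\frac{X-\Gamma_0}{\widehat L}\Big)&\le\frac32\int\exp(2s_{\ell(x)-1})\,dx\\
&\lesssim1+\sum_ke^{-8s_k}\lesssim1,
\end{align*}
where the expectation is over the coupling only.

Do the same for the second sample, and glue the two couplings along Lebesgue measure. By convexity, we obtain a coupling of the two empirical measures whose cost at scale $2\widehat L$ is $O(1)$. By the Birkhoff--von Neumann theorem, some matching does at least as well. Finally, $\Psi(v/C)\le\Psi(v)/C$ for $C\ge1$, which gives \eqref{eq:feasible} with $L\lesssim\Lambda$.
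\end{IEEEproof}

\section{Obstructions from Plateaus}\label{sec:lower}

Here we prove the lower bound in Theorem~\ref{thm:main}. We condition on the second sample, which may be any set of $N$ points in the square.

\subsection{The displacement as a martingale in scale}

Given a matching $\pi$, choose $(i,a)$ uniformly in $[1:N]\times[0,1]$ and put
\[
v=\frac{X_i-Y_{\pi(i)}}{\sigma},\qquad\xi=(1-a)X_i+aY_{\pi(i)}.
\]
We write $\mathsf P$ and $\mathsf E$ for probability and expectation over $(i,a)$. Let $\bar k=\lfloor K/20\rfloor$. For $k\le\bar k$, let $\mathcal G_k$ be generated by the dyadic square of side $2^{-k}$ that contains $\xi$, and put $v_k=\mathsf E[v\,|\,\mathcal G_k]$.

The next result is a local and anisotropic form of the lower bound of \cite{AKT}. Its proof, given in the Appendix, adapts the stopped test function used in \cite{AKT,Tbook}.

\begin{lemma}\longthmtitle{Fluctuation on a block of scales}\label{lem:block}
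With probability tending to one, uniformly in the second sample, the following holds for every matching with $\mathsf E\|v\|\le K$. For each $k\le\bar k$ there is an event $\mathcal B_k\in\mathcal G_k$ with $\mathsf P(\mathcal B_k)\le e^{-\sqrt K/20}$, outside which
\begin{multline*}
\mathsf E\big[\,|p\cdot(v_{k+r}-v_k)|+|p'\cdot(v_{k+r}-v_k)|\ \big|\ \mathcal G_k\big]\\
\ge c\sqrt{r|p\wedge p'|/K}.
\end{multline*}
This holds simultaneously for all integers $r\in[\sqrt K,\bar k-k]$ and all $p,p'\in K\bB$ with $|p\wedge p'|\ge1/K$.
\end{lemma}

\subsection{Worst-case expectations}

Assume the conclusion of Lemma~\ref{lem:block} for our matching. Fix $\theta_1,\theta_2\in K^{1/2}\bB$ with $|\theta_1\wedge\theta_2|=1$. For $t\in[0,1]$, $s\ge0$, and $\mu\in\R$, define
\[
H(t,s,\mu)=\sup_\omega\mathsf E[\omega\,(\theta_1+\mu\theta_2)\cdot v].
\]
The supremum is over $\mathcal G_{\lfloor t\bar k\rfloor}$-measurable $\omega$ with $0\le\omega\le e^s$ and $\mathsf E\omega=1$. This is a conditional value-at-risk, that is, a worst-case expectation over laws with bounded likelihood ratio. It is nondecreasing in $t$ and $s$, and convex in $\mu$.

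\begin{prop}\longthmtitle{Growth of the worst case}\label{prop:H}
Let $n\ge1$ be an integer with $s+2n\le K^{1/10}$. Let $\tau,\delta\in[K^{-1/10},1]$ with $t+\tau\le1$. Then
\begin{multline*}
\tfrac12H(t+\tau,s+2n,2\delta)+\tfrac12H(t+\tau,s+2n,0)\\
\ge H(t,s,\delta)+c\sqrt{\tau\delta}\,n^{1/4}.
\end{multline*}
\end{prop}
\begin{IEEEproof}
Put $r=\lfloor\tau\bar k/n\rfloor\ge\sqrt K$, $k_l=\lfloor t\bar k\rfloor+lr$, and $\delta'=\delta/(4\sqrt n)$. Start from any $\omega_0$ allowed in $H(t,s,\delta)$, and from $\mu_0=\delta$. Step $l\in\{0,\dots,n-1\}$ is \textit{active} if $|\mu_l-\delta|\le\delta/2$ and $\mathcal B_{k_l}$ does not occur.

Write $D=v_{k_{l+1}}-v_{k_l}$. In an active step, let $\varsigma$ and $\varsigma'$ be the signs of $(\theta_1+\mu_l\theta_2)\cdot D$ and $\theta_2\cdot D$, each centered conditionally on $\mathcal G_{k_l}$. In an inactive step, let $\varsigma=\varsigma'=0$. Set
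\[
\omega_{l+1}=\omega_l\Big(1+\frac\varsigma4\Big),\qquad\mu_{l+1}=\mu_l+\frac{\delta'\varsigma'}{4+\varsigma}.
\]
Since $|\varsigma|,|\varsigma'|\le2$, we have $0\le\omega_l\le(3/2)^le^s$, $|\mu_{l+1}-\mu_l|\le\delta'$, and $\mu_l\in[0,2\delta]$.

Both $\omega_l$ and $\omega_l\mu_l$ are martingales, so $\mu_l$ is a martingale under $\omega_n\mathsf P$. Under this law, Chebyshev's inequality bounds the probability of $|\mu_l-\delta|>\delta/2$ by $1/4$. The event $\mathcal B_{k_l}$ has probability at most $\exp(K^{1/10}-\sqrt K/20)\le1/4$. Thus each step is active with probability at least $1/2$.

Let $p_l=\omega_l(\theta_1+\mu_l\theta_2)$. Then
\[
p_{l+1}-p_l=\tfrac14\omega_l\big(\varsigma(\theta_1+\mu_l\theta_2)+\varsigma'\delta'\theta_2\big).
\]
This increment and $D$ both have conditional mean zero. By Lemma~\ref{lem:block},
\begin{align*}
&\mathsf E[(p_{l+1}-p_l)\cdot v]=\mathsf E[(p_{l+1}-p_l)\cdot D]\\
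&\quad=\tfrac14\mathsf E\big[\omega_l1_{\rm active}\big(|(\theta_1+\mu_l\theta_2)\cdot D|+\delta'|\theta_2\cdot D|\big)\big]\\
&\quad\ge c\sqrt{r\delta'/K}.
\end{align*}
Summing over $l$ gives $\mathsf E[p_n\cdot v]\ge\mathsf E[p_0\cdot v]+c\sqrt{\tau\delta}\,n^{1/4}$.

Finally, $\omega^+=\omega_n\mu_n/\delta$ and $\omega^-=2\omega_n-\omega^+$ have mean one and take values in $[0,e^{s+2n}]$. They satisfy
\[
p_n=\tfrac12\omega^+(\theta_1+2\delta\theta_2)+\tfrac12\omega^-\theta_1 .
\]
Taking the supremum over $\omega_0$ proves the claim.
\end{IEEEproof}

\begin{IEEEproof}[Proof of the lower bound in Theorem~\ref{thm:main}]
We may assume that $\Lambda:=\Lambda_{J'}(\Psi)>1$, and that a matching satisfies \eqref{eq:feasible} with some $L\in[1,\Lambda]$. Let the plateau $I$, with direction $\theta$, attain \eqref{eq:Lambda}. Put $\lambda=\max_{j\in I}2^{-j/2}|E_j|$ and $L'=L\sqrt\lambda$. Since $\Lambda^4=\log(1+\#I)/\lambda^2$, we must prove that
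\begin{align}\label{eq:goal}
\log(1+\#I)\lesssim L'^4 .
\end{align}

Let $w=h_{E_{\min I}}(\theta)$, and choose $e\in E_{\min I}$ with $\theta\cdot e=w$. For $j\in I$ and $u\in E_j$, we have $|\theta\cdot u|\le2w$. We also have $|e\wedge u|\le|E_j|/2$, because $E_j$ contains the parallelogram with vertices $\pm e,\pm u$. Define $\theta_1,\theta_2$ by
\[
\theta_1\cdot u=\sqrt\lambda\,\theta\cdot u/w,\qquad\theta_2\cdot u=(e\wedge u)/\sqrt\lambda .
\]
Then $|\theta_1\wedge\theta_2|=1$.

Suppose that $0\le\omega\le\exp(2^j)$ and $\mathsf E\omega=1$. By \eqref{eq:feasible}, evenness, and Jensen's inequality, $\mathsf E[\omega\varsigma v]\in LE_j$ for any random sign $\varsigma$. Hence, for $j\in I$,
\begin{align}\label{eq:moments}
\mathsf E[\omega|\theta_1\cdot v|]\le2L',\qquad\mathsf E[\omega|\theta_2\cdot v|]\le L'2^{j/2}.
\end{align}
The inequalities $2^j\le K^{1/10}$, $\#I\le\log K$, and $1\le L\le\Lambda$ imply $K^{-1/20}\le\lambda\le\log K$ and $L'^4\le\log K$. Also, $\bB\subset E_j\subset\frac12|E_j|\bB$. It follows that $\mathsf E\|v\|\le K$ and $\theta_1,\theta_2\in K^{1/2}\bB$. They also place all the parameters used below in the range of Proposition~\ref{prop:H}.

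For $j\in I$ and $s\le2^j$, put $G_j(t,s,x)=H(t,s,2^{-j/2}x)$. By \eqref{eq:moments}, $G_j$ is $L'$-Lipschitz in $x$ and $|G_j(t,s,0)|\le2L'$. Proposition~\ref{prop:H} with $t=s=0$, $\tau=1$, $n=2^{j-1}$, and $\delta=2^{-j/2}$ gives $6L'\ge c$. To prove \eqref{eq:goal}, it therefore suffices to show that $\log(1+\#I)\lesssim(1+L')^4$.

Let $\eta\le1/4$ be a power of two, to be chosen, and put $I'=\{j\in I\,|\,\eta2^j\ge2\}$. Assume for now that $I'$ is nonempty. Take $x=2^{-l}$ with $1\le l\le\log_2\#I'$, and $j\in I'$. Proposition~\ref{prop:H} with $\tau=\eta x$, $n=\eta2^{j-1}$, and $\delta=2^{-j/2}x$ gives
\begin{multline}\label{eq:G}
\tfrac12\sum_{x'\in\{0,2x\}}G_j(t+\eta x,s+\eta2^j,x')\\
\ge G_j(t,s,x)+c\,\eta^{3/4}x .
\end{multline}
We average uniformly over $t\in[0,\frac12]$, over $j\in I'$, and over the $1/(2\eta)$ values $s\in[2^{j-1},2^j)$ that are multiples of $\eta2^j$. Let $\bar G(x)$ denote the average of $G_j(t,s,x)$.

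Since $|G_j|\le3L'$ for $x'\in[0,1]$, the shift in $t$ changes the average by at most $12L'\eta x$. The shift in $s$ telescopes for each $j$. Moreover, by monotonicity,
\[
\sum_{j\in I'}\big(H(t,2^j,0)-H(t,2^{j-1},0)\big)\le4L'.
\]
So the shift in $s$ increases the average by at most
\[
\frac{2\eta}{\#I'}\big(4L'+4L'x\,\#I'\big)\le16L'\eta x .
\]
Choose $\eta\asymp(1+L')^{-4}$ such that $28L'\eta\le c\,\eta^{3/4}/2$, with $c$ as in \eqref{eq:G}. Averaging \eqref{eq:G} and dividing by $x$, we get
\[
\frac{\bar G(2x)-\bar G(0)}{2x}-\frac{\bar G(x)-\bar G(0)}{x}\ge\frac c2\,\eta^{3/4}.
\]
These difference quotients lie in $[-L',L']$. Summing over $l$ gives $\lfloor\log_2\#I'\rfloor\lesssim L'\eta^{-3/4}\lesssim(1+L')^4$. Whether or not $I'$ is empty, $\#I\le\#I'+\log_2(2/\eta)$, and \eqref{eq:goal} follows.
\end{IEEEproof}

\section{Application to Coordinatewise Costs}\label{sec:app}

We return to the example of Section~\ref{sec:pf}. Let $\psi:[0,\infty)\to[0,\infty)$ be convex and strictly increasing, with $\psi(0)=0$ and $\psi(1)\le1$.

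\begin{corollary}\longthmtitle{Sharp form of Shor's theorem}\label{cor:shor}
The following are equivalent.

(i) For some $L$, with probability tending to one, there is a matching whose normalized displacements $v^i$ satisfy
\[
\max_i|v_1^i|\le L,\qquad\frac1N\sum_i\psi(|v_2^i|/L)\le1 .
\]

(ii) For some $a>0$,
\[
\sum_{j\ge1}\exp\big(-a\,2^{-j}\,\psi^{-1}(e^{2^j})^2\big)<\infty .
\]

In particular, if $\log\psi(x)\asymp x^2/(\log\log x)^b$ for large $x$, then (i) holds exactly when $b\ge1$.
\end{corollary}
\begin{IEEEproof}
Let $\Psi(v)=\psi(|v_2|)$ if $|v_1|\le1$, and $\Psi(v)=\infty$ otherwise. Then $|E_j|=4\psi^{-1}(e^{2^j})$, and all the indices form one plateau. A convergent series in (ii) can be made smaller than $1/2$ by increasing $a$, so Corollary~\ref{cor:test} gives the equivalence. In the example, $2^{-j}|E_j|^2\asymp(\log j)^b$ for large $j$.
\end{IEEEproof}

Talagrand's conjecture \cite{Tbook} concerns exponents with $1/\alpha+1/\alpha'=1/2$, and by symmetry we may take $\alpha\in[4,\infty]$. It asks for a constant $L$ and a matching such that
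\begin{align}\label{eq:tal}
\sum_i\exp|v_1^i/L|^{\alpha}\le2N,\qquad\sum_i\exp|v_2^i/L|^{\alpha'}\le2N .
\end{align}
For $\alpha=\infty$, the first condition means $\max_i|v_1^i|\le L$. Theorem~\ref{thm:main} determines the best constant in both $\alpha$ and $N$.

\begin{corollary}\longthmtitle{Exact order in Talagrand's family}
With probability tending to one, uniformly in $\alpha\in[4,\infty]$, the least $L\ge1$ for which \eqref{eq:tal} can be achieved satisfies
\[
L\asymp\big(\log\min\{\alpha,\log\log N\}\big)^{1/4}.
\]
Thus the constant has order $(\log\alpha)^{1/4}$ for fixed finite $\alpha$, and order $(\log\log\log N)^{1/4}$ for $\alpha=\infty$.
\end{corollary}
\begin{IEEEproof}
Take $\Psi(v)=\frac14(\exp|v_1|^\alpha+\exp|v_2|^{\alpha'}-2)$. For $\alpha=\infty$, read the first exponential as $1$ if $|v_1|\le1$ and as $\infty$ otherwise. By convexity, the least $L$ lies between $L_N(\Psi)$ and $4L_N(\Psi)$.

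The set $E_j$ contains the rectangle with half-sides $2^{j/\alpha},2^{j/\alpha'}$, and is contained in the one with half-sides $2^{(j+1)/\alpha},2^{(j+1)/\alpha'}$. Hence $|E_j|\asymp2^{j/2}$, every plateau has at most $2\alpha+1$ elements, and the indices $j\le\alpha$ form a plateau in the horizontal direction. Therefore $\Lambda_n\asymp(\log\min\{\alpha,n\})^{1/4}$ for $n\ge2$. Both $J$ and $J'$ have order $\log\log N$.
\end{IEEEproof}

The proofs also apply when the $Y_i$ are evenly spread deterministic points, as in \cite{Tbook}. Such points are coupled to Lebesgue measure with displacement $O(N^{-1/2})$, and the lower bound allows any second sample.

\section{Conclusions}

We have characterized the even convex costs for which two uniform samples in the square can be matched at scale $\sqrt{\log N/N}$. The criterion combines the areas of the level sets with the lengths of their plateaus, and it gives the best scaling factor up to universal constants. We have not identified those constants. At finite $N$, our lower bound uses only the levels $2^j\le(\log N)^{1/10}$. The two bounds therefore match for admissible costs and for Talagrand's family, but they need not match for every inadmissible cost. Extending the lower bound to all levels, and treating nonuniform densities, remain open.

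\appendix

\subsection{Proofs from Section~\ref{sec:upper}}

\begin{IEEEproof}[Proof of Lemma~\ref{lem:round}]
We work in the coordinates in which $P$ is the unit square, and write $|Q|_0$ for area in these coordinates.

We start with (iii). A child has horizontal extent at most $1/4$, vertical extent at most $5/8$, and area at most $3/32$. Any parallelogram of the plan has sides $a=\frac\delta2(1,\beta)$ and $b=(0,h)$, with $\delta/(4\chi^2)\le h\le\delta$. For a child, we also have $h\le2\delta/\chi^2$.

The matrix $G=S^{-1}B$ has singular values $\chi$ and $1/\chi$, and $a$ lies along the major axis of $G\bB$. Hence
\[
\|G^{-1}a\|\le\frac{\delta}{\sqrt2\,\chi}\le2\sqrt{\delta h/2},\qquad\|G^{-1}b\|\le\chi h .
\]
For a child, the second quantity is also at most $2\sqrt{\delta h/2}$. Since $S'=S[a\ b]/\sqrt{\delta h/2}$, we get $\|B^{-1}S'\|\le3$. The inclusion for $R-R$ follows, for parallelograms, from the bound on $\|G^{-1}a\|$ and from $\|b\|\le\sqrt{\delta h}$. The square and the trapezoids have diameter $O(\sqrt{|R|_0})$, which gives the inclusion for them.

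We next construct the fields. For a cut of $Q$, let
\[
\varrho=\sqrt{N|Q|}\sum_a(\rho(Q_a)-\rho(Q))1_{Q_a}.
\]
This function has integral zero and $|\varrho|\le Z_Q$. We find $\varphi$, linear in $\varrho$, with $\operatorname{div}\varphi=\varrho$. In the original coordinates we then put
\[
u_Q=\frac{A\varphi}{\sqrt{N|Q|}}=\frac{S\varphi}{\sqrt{N|Q|_0}} .
\]

For cuts (a) and (b), write $Q=\{|x_1|\le\delta'/2,\ 0\le x_2\le H(x_1)\}$. Here $H$ is affine with values in $[\delta'/2,3\delta'/2]$, and $\delta'=1$ for the square. Let $\kappa$ be the symmetric tent function on $[0,\delta'/2]$ with integral one, and let $F(x_1)=\int_0^{H(x_1)}\varrho\,dx_2$. On $Q$, define
\begin{align*}
\varphi_1&=\kappa(x_2)\int_{-\delta'/2}^{x_1}F,\\
\varphi_2&=\int_0^{x_2}\big(\varrho(x_1,u)-F(x_1)\kappa(u)\big)du .
\end{align*}
After extension by zero, $\varphi_1$ is Lipschitz and $\varphi_2$ is Lipschitz on every vertical line. Thus $\operatorname{div}\varphi=\varrho$ on $\R^2$. The function $F$ is affine on each half of the base, with slope $O(Z_Q)$ and size $O(\delta'Z_Q)$. Consequently, $\|\varphi(x)\|\lesssim Z_Qx_2$, and $\varphi$ is $CZ_Q$-Lipschitz on each piece.

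For a cut (c), let $\varphi_1=0$ and let $\varphi_2$ be the vertical primitive of $\varrho$, starting from the lower side. This field is affine on each half. If $l$ halvings have preceded the cut, then $\|\varphi\|/\sqrt{|Q|_0}\lesssim2^{-l/2}Z_Q$.

Let $P'$ be the child in the plan that contains $x$, and let $\mathcal T_\delta$ be the last trapezoid containing it. Give weight $\omega_Q=1$ to the square, weight $\delta/\delta'$ to the trapezoid $\mathcal T_{\delta'}\supset P'$, and weight $2^{-l/2}$ to the halving above. These weights are known before the round, and their sum is at most $7$.

The child $P'$ has diameter $O(\delta)$ and lies within $O(\delta)$ of the common base line of its trapezoids. Therefore, for each cut $Q\supset P'$, the field $\varphi/\sqrt{|Q|_0}$ is $O(\omega_QZ_Q)$ on $P'$. It varies by $O(\vartheta\omega_QZ_Q)$ between the points in (ii). The pathwise claims follow with $Z=C\sum\omega_QZ_Q$, summed over the attempted cuts that contain $x$.

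Finally, whether a cut is attempted is known before its counts are revealed. Those counts are multinomial, with at most $\frac32N|Q|$ trials. So $\varrho$ has conditional mean zero, and Hoeffding's inequality gives $\bE[e^{cZ_Q^2}\,|\,\text{past}]\le2$. The first fact yields $\bE\widetilde\Delta(x)=0$. The second, with Jensen's inequality for the weights $\omega_Q$, yields $\bE e^{cZ^2}\le2$.
\end{IEEEproof}

\begin{IEEEproof}[Proof of Lemma~\ref{lem:horizon}]
Areas at least halve at each cut, so $O(K)$ cuts containing $x$ are attempted. The probability that one of them has $Z_Q^2>u/16$ is $O(Ke^{-cu})$. Suppose that none does, but that $N|R|>u$. Since the cut of $R$ was rejected, we must have $|\rho(R)-1|>1/4$.

The densities of the successive pieces containing $x$ form a martingale that starts within $\sigma$ of $1$. Its increments are conditionally sub-Gaussian with variance parameter $C/(N|Q|)$. Over the cuts with $N|Q|>u$, these parameters sum to $O(1/u)$. The maximal inequality bounds the probability of the deviation by $2e^{-cu}$.
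\end{IEEEproof}

\begin{IEEEproof}[Proof of Lemma~\ref{lem:param}]
We use an elementary fact. Let $D$ be a symmetric convex body and $\theta$ a unit vector. Let $e\in D$ maximize $\theta\cdot e$, and let $f$ be an endpoint of the chord $D\cap\theta^\perp$. The central chord is the longest one in its direction, so
\begin{align}\label{eq:chord}
|D|/4\le h_D(\theta)\|f\|=|e\wedge f|\le|D|/2 .
\end{align}
If $D\subset D'$, the parallelogram spanned by $\pm f$ and the extreme points of $D'$ in direction $\pm\theta$ gives $|D'|\ge2h_{D'}(\theta)\|f\|$. Hence $D'\subset2(|D'|/|D|)D$.

Group the indices $j\le J$ by the value of $\lfloor\log_2|E_j|\rfloor$, and let $j_1<\dots<j_n$ be the last indices of the groups. Then $D_i\subset4E_j$ for the first index $j$ of the $i$-th group, which proves (i). Moreover,
\begin{align}\label{eq:geom}
|D_i|\le2^{i-k+1}|D_k|\quad\text{for }i\le k .
\end{align}

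Write $h_i=h_{D_i}$. For each $i$, let $i^*\le n$ be the largest index such that $h_{i^*}(\theta_i)\le2h_i(\theta_i)$ for some unit vector $\theta_i$. Take $e_i,f_i$ as in \eqref{eq:chord} for $D_i$ and $\theta_i$. We claim that, for $k\ge i$ and any unit vector $\theta$ with $h_k(\theta)\le2h_i(\theta)$,
\begin{align}\label{eq:angle}
|\theta\cdot f_i|\le8h_i(\theta)|D_i|/|D_k| .
\end{align}
Indeed, $k\le i^*$, so $D_k$ lies in two strips with normals $\theta,\theta_i$ and half-widths $2h_i(\theta),2h_i(\theta_i)$. Thus $|\theta\wedge\theta_i||D_k|\le16h_i(\theta)h_i(\theta_i)$. Since $|\theta\cdot f_i|=|\theta\wedge\theta_i|\,\|f_i\|$, the claim follows from \eqref{eq:chord}.

Put $g_i^0=\exp(-4\Lambda^4|D_i|^2/s_i)$. Fix $k$ and $\theta$, and split $[1:k]$ into the classes
\[
I_l=\{i\,|\,2^{-l-1}<h_i(\theta)/h_k(\theta)\le2^{-l}\},\qquad l\ge0 .
\]
Each nonempty class corresponds to a plateau. Inequality \eqref{eq:rank}, which holds with $\Lambda=\Lambda_J$ for plateaus in $[1:J]$, gives $g_i^0\le1/16$ and $\sum_{i\in I_l}\sqrt{g_i^0}\le1$. Applying \eqref{eq:angle} and \eqref{eq:geom} with the last index of $I_l$, we obtain
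\[
\sum_{i\in I_l}\bigg(\sqrt{g_i^0}\,\frac{|\theta\cdot e_i|}{h_k(\theta)}+\Big(\frac{|\theta\cdot f_i|}{h_k(\theta)}\Big)^{1/2}\bigg)\lesssim2^{-l/2}.
\]
By John's theorem, $\|v\|_{D_k}$ is at most a constant times the sum of $|\theta\cdot v|/h_k(\theta)$ over two fixed directions. Summing over $l$ and over these directions proves (iii) with $g_i^0$ in place of $g_i$.

Finally, put
\[
g_i=\min\Big\{\frac13,\ \max\Big\{g_i^0,\ K^{-1/2},\ \max_{k\ge i}\frac{s_k}{K}\|f_i\|_{D_k}\Big\}\Big\}.
\]
The two new terms add to the sum in (iii) at most
\[
nK^{-1/4}+\sum_k\sqrt{s_k/K}\sum_{i\le k}\|f_i\|_{D_k}^{1/2}\lesssim1 .
\]
Property (iv) holds because $s_k\le2K$ and $\|f_i\|_{D_k}\le\|f_i\|_{D_i}=1$. Since $g_i\ge g_i^0$, we have $\sqrt{s_iM_i}\le2\Lambda^2|D_i|$, and (ii) follows from \eqref{eq:chord}.
\end{IEEEproof}

\subsection{Proofs from Section~\ref{sec:lower}}

\begin{IEEEproof}[Proof of Lemma~\ref{lem:block}]
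It suffices to consider $(p,p')$ in a $K^{-4}$-net of the allowed pairs, which has at most $K^C$ elements. This is because $|p\cdot u|+|p'\cdot u|\ge\|u\|/(2K^2)$ for all $u$.

Fix such a pair, an integer $r$, and a dyadic square $Q$ of side $2^{-k}$. Let $A$ be the unimodular matrix with $A^{-\top}=[p\ p']/\sqrt{|p\wedge p'|}$. For integers $l\in[k+r/3,k+2r/3]$, an \textit{$l$-cell} is the image under $A$ of a dyadic square of side $2^{-l}$. Let $\Omega$ be the union of the coarsest such cells contained in $Q$. Since $\|A\|\le K^C$, we have $|\Omega|\ge|Q|/2$. Only cells in $\Omega$ are used below.

\textit{Step 1: a regularity event.} Fix a smooth function $\psi$, compactly supported in $(0,1)^2$, with $\int\psi=0$ and $\int\psi^2=1$. For an $l$-cell $S=A(2^{-l}(z+[0,1]^2))$, put $\psi_S(x)=2^{-l}\psi(2^lA^{-1}x-z)$. For a function $f$, write
\[
\nu(f)=N^{-1/2}\sum_i\big(f(X_i)-f(Y_i)\big).
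\]
The variable $\nu(\psi_S)$ is a constant plus a centered i.i.d.\ sum of variance $|S|^2$. Since $N|S|\ge N^{0.9}$, the Berry--Esseen theorem gives $\bE\min\{|\nu(\psi_S)|,|S|\}\ge c_1|S|$, with $c_1$ universal.

Let $\Sigma_l$ be the sum of these minima over the $l$-cells. Resampling one point changes $\Sigma_l$ by $O(2^{-l}N^{-1/2})$, and only if the old or the new point lies in $Q$. The Efron--Stein inequality gives $\operatorname{Var}\Sigma_l\lesssim4^{-l}|Q|$. Hence
\[
\bP(\Sigma_l<c_1|\Omega|/2)\lesssim4^{k-l}\le4^{-\sqrt K/3}.
\]
Call $Q$ \textit{irregular} if this event occurs for some $r$, $l$, and pair in the net. By Markov's inequality, with probability tending to one, the irregular squares of all generations have total area at most $e^{-\sqrt K/4}$. Also with probability tending to one, the fraction of the $X_i$ in every axis-parallel rectangle of $[0,1]^2$ is within $N^{-1/4}$ of its area. We assume both events from now on.

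For a matching with $\mathsf E\|v\|\le K$, we have $\mathsf P(\|\xi-X_i\|>N^{-1/4})\le K^{3/2}N^{-1/4}$. Comparing with slightly smaller and larger rectangles, we get
\begin{align}\label{eq:mass}
\big|\mathsf P(\xi\in Q')-|Q'|\big|\le N^{-1/10}|Q'|
\end{align}
for all dyadic squares $Q'$ of side at least $2^{-\bar k}$. Let $\mathcal B_k$ be the event that the square of $\xi$ in generation $k$ is irregular, or that $\mathsf E[\|v\|\,|\,\mathcal G_k]>e^{\sqrt K/10}$. By \eqref{eq:mass} and Markov's inequality, $\mathsf P(\mathcal B_k)\le e^{-\sqrt K/20}$. Let $Q$ be a square outside $\mathcal B_k$.

\textit{Step 2: a test function.} In this step, derivatives are taken in the coordinates $A^{-1}x$. We define functions $f_l$ recursively, and write $f_{<l}$ for the sum of the earlier ones. The coarsest cells are \textit{live}. A finer $l$-cell is live if its parent is live and $\|\nabla f_{<l}\|\le C_1\sqrt r$ at its center. Set
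\[
f_l=\sum_{S\text{ live}}\operatorname{sign}(\nu(\psi_S))\,\psi_S,\qquad f=\sum_lf_l .
\]
We have $|f_l|\lesssim2^{-l}$, $\|\nabla f_l\|\lesssim1$, and $\|\nabla^2f_l\|\lesssim2^l$. So $\nabla f_{<l}$ varies by $O(1)$ on an $l$-cell. It follows that $\|\nabla f\|\le C_1\sqrt r+C$ everywhere, and that $\|\nabla f\|\ge C_1\sqrt r-C$ on every cell that is not live.

Integration by parts gives $|\int\nabla f_l\cdot\nabla f_{l'}|\lesssim2^{-|l-l'|}|\Omega|$, and therefore $\int\|\nabla f\|^2\lesssim r|\Omega|$. For a large universal $C_1$, the cells that are not live thus cover an area of at most $c_1|\Omega|/4$. Since $Q$ is not irregular,
\begin{align}\label{eq:gain}
\nu(f)\ge\sum_l\big(\Sigma_l-c_1|\Omega|/4\big)\ge c\,r|Q| .
\end{align}

\textit{Step 3: testing the matching.} In the original coordinates, $f$ is smooth and supported in $Q$. It satisfies $\|\nabla^2f\|\le K^C2^{k+2r/3}$ and, for all $u\in\R^2$,
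\begin{align}\label{eq:grad}
|\nabla f\cdot u|\lesssim\sqrt{r/|p\wedge p'|}\,\big(|p\cdot u|+|p'\cdot u|\big).
\end{align}
Integrating along the matched segments gives $\nu(f)=\sqrt K\,\mathsf E[\nabla f(\xi)\cdot v]$.

Let $F$ be the Lebesgue average of $\nabla f$ on each dyadic square of side $2^{-k-r}$. It satisfies \eqref{eq:grad}, and $\|F-\nabla f\|\le K^C2^{-r/3}$. Because $\int F=0$, \eqref{eq:mass} gives $\|\mathsf EF(\xi)\|\le K^CN^{-1/10}|Q|$. On $Q$, the vector $v_k$ is constant and $\mathsf E[\|v\|\,|\,\mathcal G_k]\le e^{\sqrt K/10}$. Since $r\ge\sqrt K$, these estimates yield
\[
\nu(f)=\sqrt K\,\mathsf E[F(\xi)\cdot(v_{k+r}-v_k)]+o(|Q|),
\]
uniformly in all parameters. Combining this with \eqref{eq:gain}, \eqref{eq:grad}, and \eqref{eq:mass} proves the lemma.
\end{IEEEproof}

\end{document}
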